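\documentclass[reqno, 11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\Ln}{\mathcal{L}^{n}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\avg}{\operatorname*{avg}}

\begin{document}
\title[Regular Points, Linearity and Brenier's Theorem]{Regular Points, Linearity and Brenier's Theorem in Carnot Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
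\keywords{Brenier's theorem, Monge problem, Carnot group, abnormal geodesic}

\begin{abstract}
We prove Brenier's theorem in every Carnot group for compactly supported densities of bounded variation: the optimal transport plan is unique, is induced by a map, and moves mass along normal geodesics. Nothing is assumed about the step or about abnormal geodesics. The proof shows that first variations of geodesics act linearly at regular pairs of points, and that almost every pair is regular. For densities in $W^{2,1}$ we also prove absolute continuity of the displacement interpolation and solve Monge's problem for the distance cost.
\end{abstract}

\maketitle

\section{Introduction}

A Carnot group (Definition \ref{Carnotdef}) is a nilpotent Lie group in which one may travel only in the directions of the first layer of a stratified Lie algebra. The length of the shortest admissible route between two points is their Carnot--Carath\'eodory distance $d$. These groups are the local models of sub-Riemannian geometry \cite{ABB, LeD}, so they are the natural place to test whether a Riemannian theorem survives in that setting.

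One such theorem is due to Brenier \cite{Bre} and McCann \cite{McC}. It says that the cheapest way to carry an absolutely continuous measure $\mu$ to a measure $\nu$, at cost $d^{2}$, is unique and is given by a map. Ambrosio and Rigot \cite{AR} proved this in the Heisenberg group. Agrachev and Lee \cite{AL} and Figalli and Rifford \cite{FR} extended it to sub-Riemannian manifolds whose squared distance is locally Lipschitz in charts, at least off the diagonal. This covers all Carnot groups of step two. Badreddine \cite{Bad} treated structures of rank two in dimension four, and there is another approach through the measure contraction property \cite{BR, CM}.

The obstacle in higher step is the presence of abnormal geodesics. A Carnot group can contain geodesics which do not solve the normal geodesic equation \cite{GK}. Its distance can fail to be Pansu differentiable at the end of every horizontal segment \cite{PS20}, and the measure contraction property already fails in the Engel group \cite{BoR}. To our knowledge, existence of optimal maps in a general Carnot group has remained open even when both measures have smooth densities. See \cite{Rif} for background on this problem.

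In this paper we prove Brenier's theorem in every Carnot group, for every cost $d^{p}$ with $p>1$, when $\mu$ and $\nu$ have compactly supported densities of bounded variation. This includes all compactly supported Lipschitz densities, and the uniform measures on bounded sets of finite Euclidean perimeter.

Our starting point is the proof of Pansu's theorem by Pinamonti and Speight \cite{PS17}, which builds on Banach space arguments from \cite{LP, PZ}. They call a point regular for a Lipschitz function if each directional derivative at the point also governs the function on nearby parallel lines. Control of this kind lets one perform several moves in succession, although only the first starts at the given point. It is the mechanism by which they show that directional derivatives act linearly and combine into a differential. We apply this idea to Kantorovich potentials. Lines are replaced by the geodesics along which mass travels, parallel lines by their left translates, and directions by first variations of their endpoints.

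The results are organized as follows.

To each pair $(x,y)$ matched by an optimal plan we attach a gap $g_{x,y}(h)\geq 0$, which measures how far the translated pair $(hx,hy)$ is from being matched. The pair is regular (Definition \ref{defregular}) if the gap is $o(r)$ on average over $|h|\leq r$, along a sequence of scales. Theorem \ref{linear} shows that, for two regular pairs with the same first point, the first variations of the two geodesics act linearly. It follows that both geodesics are normal with a common covector, so they coincide (Corollary \ref{covector}). The potential is never differentiated in a non-horizontal direction.

In \cite{PS17} irregular points are shown to be rare by porosity. We use averaging instead. The mean gap depends only on $\mu$ and $\nu$, and in a group of step $s$ it is at most $Cr^{1/s}\omega(r)$, where $\omega$ is the $L^{1}$ modulus of continuity of the densities (Proposition \ref{aeregular}). This gives our main result, Theorem \ref{Brenier}: if
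\begin{equation}\label{H}
\liminf_{r\to 0}\frac{\omega(r)}{r^{1-1/s}}=0,
\end{equation}
then the optimal plan is unique and is induced by a map $T$, and almost every $x$ is joined to $T(x)$ by exactly one geodesic, which is normal. Condition \eqref{H} holds for densities of bounded variation, and also for a Baire generic pair of integrable densities (Corollary \ref{BVgeneric}).

For densities in $W^{2,1}$ the mean gap is $O(r^{2})$, and we obtain two more results in every Carnot group. The displacement interpolation between $\mu$ and $\nu$ is absolutely continuous (Theorem \ref{interpolation}), and Monge's original problem, with cost $d$, has a solution (Theorem \ref{distancecost}). In the Heisenberg group these are theorems of Figalli and Juillet \cite{FJ} and of De Pascale and Rigot \cite{DR}, respectively.

Several other ideas are borrowed. Comparing a dual solution with its own translates is the method of regularity via duality \cite{San}. Nonnegativity of the mean gap is a finite difference relative of the five gradients inequality \cite{DMSV, DMR}. Proposition \ref{ac} is modelled on the estimates of Crippa and De Lellis \cite{CD}. For the distance cost we use the secondary variational problem of \cite{AP, AKP} and an evolution argument as in \cite{BC}.

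We do not settle the problem for arbitrary absolutely continuous $\mu$ and arbitrary $\nu$. Our method needs \eqref{H}, which involves both measures, whereas the results quoted above need no such condition in the spaces they cover. The method also relies on left invariance, so it does not apply to general sub-Riemannian manifolds.

\section{Preliminaries}

We collect the standard facts that we need. References are \cite{ABB, BLU, LeD} for Carnot groups and \cite{AGS, Vil} for optimal transport.

\subsection{Carnot groups}

\begin{definition}\label{Carnotdef}
A \emph{Carnot group of step $s$} is a connected, simply connected Lie group $\bbG$ whose Lie algebra splits as $\mathfrak{g}=V_{1}\oplus \cdots \oplus V_{s}$, where $[V_{1},V_{i}]=V_{i+1}$ for $i<s$, $V_{s}\neq\{0\}$ and $[V_{1},V_{s}]=\{0\}$.
\end{definition}

Fix such a group, and an inner product $\langle\cdot,\cdot\rangle$ on $\mathfrak{g}$ for which the layers are orthogonal. Let $X_{1},\ldots,X_{m}$ be an orthonormal basis of $V_{1}$. The exponential map identifies $\bbG$ with $\mathfrak{g}=\bbR^{n}$. The identity is then $0$, the inverse of $h$ is $-h$, the group law is polynomial, and Lebesgue measure $\Ln$ is invariant under left and right translations. We write $hx$ for the group product, $x+v$ for the Euclidean sum, and $Z(x)$ for the value at $x$ of the left invariant vector field $Z\in\mathfrak{g}$.

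Let $U_{r}=\{h\in\bbG: |h|\leq r\}$ be the closed \emph{Euclidean} ball, and let $\avg_{h\in U_{r}}$ denote the Lebesgue average over it. Since the group law is smooth, there is $C_{0}\geq 2$ such that for $h,k\in U_{1}$:
\begin{equation}\label{product}
|hk|\leq C_{0}\max(|h|,|k|) \qquad \mbox{and} \qquad |hk-h-k|\leq C_{0}|h||k|.
\end{equation}
Similarly, $|yx^{-1}|$ is comparable to $|y-x|$ when $x$ and $y$ range over a compact set. The letter $C$ denotes a constant which may change from line to line. It never depends on the small parameters $h$, $r$ and $\varepsilon$.

\subsection{Carnot--Carath\'eodory distance}

An absolutely continuous curve $\gamma\colon[0,\tau]\to\bbG$ is \emph{horizontal with control} $a\in L^{2}([0,\tau];V_{1})$ if $\gamma'(t)=a(t)(\gamma(t))$ for almost every $t$. Its length is $\int_{0}^{\tau}|a|$. Every control and starting point determine such a curve, and a left translate $h\gamma$ has the same control as $\gamma$.

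The \emph{Carnot--Carath\'eodory distance} $d(x,y)$ is the least length of a horizontal curve from $x$ to $y$. A \emph{geodesic} is a curve attaining this length, parametrized with constant speed on $[0,1]$ unless we say otherwise. The distance is left invariant, its closed balls are compact, and geodesics exist. For each compact set $K$, the ball-box theorem gives:
\begin{equation}\label{Holder}
d(x,hx)\leq C|h|^{1/s} \qquad \mbox{for } x\in K \mbox{ and } h\in U_{1}.
\end{equation}
The word Lipschitz, applied to a potential, always refers to $d$.

Suppose $\gamma$ and $\sigma$ are horizontal with controls $a_{\gamma}$ and $a_{\sigma}$. Differentiating $k(t)=\sigma(t)\gamma(t)^{-1}$ gives:
\begin{equation}\label{quotient}
k'(t)=Z_{t}(k(t)), \qquad \mbox{where } Z_{t}=\Ad_{\gamma(t)}\big(a_{\sigma}(t)-a_{\gamma}(t)\big).
\end{equation}
In particular $|k'|\leq C|a_{\sigma}-a_{\gamma}|$ when both curves stay in a fixed compact set.

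\begin{definition}
For $\lambda\in\mathfrak{g}^{*}$ and $z\in\bbG$ let
\[\xi_{\lambda}(z)=\sum_{j=1}^{m}\lambda(\Ad_{z}X_{j})X_{j}\in V_{1}.\]
A horizontal curve $\gamma$ is \emph{normal with covector $\lambda$} if its control equals $\xi_{\lambda}(\gamma(t))$ for almost every $t$.
\end{definition}

This is the usual normal geodesic equation on a Lie group \cite{LeD}. A normal curve is an integral curve of a polynomial vector field. Hence it is analytic, and it is determined by its covector and its starting point.

\subsection{Pansu differentiability}

Let $w^{1}$ denote the component of $w\in\bbG$ in $V_{1}$. We will need the following theorem \cite{Pan} in Section \ref{secinterp}, both for $\bbG$ and for the Carnot group $\bbR\times\bbG$.

\begin{theorem}[Pansu]\label{Pansu}
Let $u$ be a locally Lipschitz real function on an open subset of a Carnot group. For almost every $z$ there is $\nabla_{H}u(z)\in V_{1}$ such that
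\[u(zw)=u(z)+\langle \nabla_{H}u(z),w^{1}\rangle+o(d(0,w)) \qquad \mbox{as }w\to 0.\]
\end{theorem}

\subsection{Optimal transport}

Fix $p\geq 1$ and let $c(x,y)=d(x,y)^{p}/p$. Let $\mu$ and $\nu$ be compactly supported probability measures on $\bbG$. A \emph{plan} is a probability measure $\pi$ on $\bbG\times\bbG$ with marginals $\mu$ and $\nu$. It is \emph{optimal} if it minimizes $\int c\dd\pi$, and it is \emph{induced by a map} $T$ if $\pi=(\mathrm{id},T)_{\#}\mu$.

\begin{definition}
Locally Lipschitz functions $\varphi,\psi$ on an open set $O\subset\bbG$ are \emph{potentials} if
\begin{equation}\label{admissible}
\psi(y)-\varphi(x)\leq c(x,y) \qquad \mbox{for all }x,y\in O.
\end{equation}
We call $(x,y)$ a \emph{contact pair} if equality holds.
\end{definition}

The next statement is Kantorovich duality \cite[Theorem 5.10]{Vil}, applied on a large closed ball. The potentials can be taken to be $c$-transforms, so they inherit the Lipschitz property of $c$ on that ball.

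\begin{theorem}\label{duality}
Optimal plans exist. There are potentials $\varphi,\psi$ on an open set $O\supset U_{1}\cdot(\spt\mu\cup\spt\nu)$ such that a plan is optimal if and only if it is concentrated on the set $\Gamma$ of contact pairs in $\spt\mu\times\spt\nu$. If $p=1$, one can take $O=\bbG$ and $\varphi=\psi=f$, where $f$ is $1$-Lipschitz.
\end{theorem}

\section{First variations acting linearly}

In Euclidean space, when $p>1$, the gradient of $\varphi$ at $x$ determines the point $y$ for which $(x,y)$ is a contact pair. In a Carnot group the horizontal gradient can reveal only the initial velocity of a geodesic from $x$ to $y$, and this is not enough.

\begin{example}
In the first Heisenberg group, the controls
\[\cos(\kappa t)X_{1}+\sin(\kappa t)X_{2}, \qquad |\kappa|<2\pi,\]
define geodesics starting from $0$. They have the same length and the same initial velocity, but different endpoints.
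\end{example}

In this section we recover the missing information from the behaviour of the potentials on parallel geodesics. Fix potentials $\varphi,\psi$ on an open set $O$, and a sequence of positive numbers $r_{k}\to 0$.

\begin{definition}\label{defregular}
The \emph{gap} of a contact pair $(x,y)$ is the function
\[g_{x,y}(h)=c(x,y)-\psi(hy)+\varphi(hx),\]
defined whenever $hx,hy\in O$. Let $\overline{g}_{r}(x,y)=\avg_{h\in U_{r}}g_{x,y}(h)$. The pair is \emph{regular} if $\overline{g}_{r_{k}}(x,y)/r_{k}\to 0$ as $k\to\infty$.
\end{definition}

Since $c(hx,hy)=c(x,y)$, inequality \eqref{admissible} shows that $g_{x,y}\geq 0$. Notice also that $(y,x)$ is a contact pair for the potentials $-\psi,-\varphi$, with the same gap. Hence any statement about regular pairs with a common first point has a counterpart for regular pairs with a common second point.

\subsection{Geometric lemmas}

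Let $\gamma$ be a geodesic from $x$ to $y$ with control $a$ and length $\ell$, so $|a|=\ell$ almost everywhere. If $p=1$, assume $\ell>0$. For $b\in L^{2}([0,1];V_{1})$ define
\[W_{\gamma}(b)=\int_{0}^{1}\Ad_{\gamma(t)}b(t)\dd t\in\mathfrak{g}, \qquad \Lambda_{\gamma}(b)=\ell^{p-2}\int_{0}^{1}\langle a(t),b(t)\rangle\dd t,\]
with $\Lambda_{\gamma}=0$ if $\ell=0$. These linear maps are the first variations of the endpoint and of the cost.

\begin{lemma}\label{variation}
Fix $b\in L^{2}([0,1];V_{1})$. There are points $e(\varepsilon)\in\bbG$ such that, as $\varepsilon\to 0$:
\begin{align}
e(\varepsilon)&=\varepsilon W_{\gamma}(b)+O(\varepsilon^{2}),\label{var1}\\
c(x,e(\varepsilon)y)&\leq c(x,y)+\varepsilon\Lambda_{\gamma}(b)+o(\varepsilon).\label{var2}
\end{align}
\end{lemma}

\begin{proof}
For $|\varepsilon|\leq 1$, let $\sigma$ be the horizontal curve starting from $x$ with control $a+\varepsilon b$. These curves have bounded length, so they stay in a compact set. Let $k=\sigma\gamma^{-1}$ and $e(\varepsilon)=k(1)$. Since $k(0)=0$, equation \eqref{quotient} gives $|k|\leq C|\varepsilon|$. We have $|Z(k)-Z|\leq C|Z||k|$ for $Z\in\mathfrak{g}$ and bounded $k$, so integrating \eqref{quotient} gives \eqref{var1}.

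The curve $\sigma$ joins $x$ to $e(\varepsilon)y$, hence
\[c(x,e(\varepsilon)y)\leq \|a+\varepsilon b\|_{L^{2}}^{p}/p.\]
At $\varepsilon=0$ the right side equals $c(x,y)$ and has derivative $\Lambda_{\gamma}(b)$. This proves \eqref{var2}.
\end{proof}

The second lemma turns a variation of $\gamma$ into a move for $\varphi$. The move can start at any point $hx$ near $x$, and the only price is the gap.

\begin{lemma}\label{move}
Suppose $(x,y)$ is a contact pair, and let $e=e(\varepsilon)$ be as in Lemma \ref{variation}. For all sufficiently small $h$ and $\varepsilon$:
\[\varphi(hex)-\varphi(hx)\leq \varepsilon\Lambda_{\gamma}(b)+g_{x,y}(he)+o(\varepsilon),\]
where the term $o(\varepsilon)$ does not depend on $h$.
\end{lemma}

\begin{proof}
The definition of the gap gives
\[\varphi(hex)=g_{x,y}(he)-c(x,y)+\psi(hey).\]
By \eqref{admissible} and left invariance,
\[\psi(hey)\leq \varphi(hx)+c(hx,hey)=\varphi(hx)+c(x,ey).\]
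Combine these two relations with \eqref{var2}.
\end{proof}

\subsection{From variations to covectors}

We now perform two moves in succession, using a different geodesic for each.

\begin{theorem}\label{linear}
Let $(x,y_{1})$ and $(x,y_{2})$ be regular contact pairs, and let $\gamma_{i}$ be a geodesic from $x$ to $y_{i}$. If $p=1$, assume $y_{1},y_{2}\neq x$. Then for all $b_{1},b_{2}\in L^{2}([0,1];V_{1})$:
\[W_{\gamma_{1}}(b_{1})+W_{\gamma_{2}}(b_{2})=0 \quad\Longrightarrow\quad \Lambda_{\gamma_{1}}(b_{1})+\Lambda_{\gamma_{2}}(b_{2})=0.\]
\end{theorem}

\begin{proof}
Suppose $W_{\gamma_{1}}(b_{1})+W_{\gamma_{2}}(b_{2})=0$, and let $\Lambda=\Lambda_{\gamma_{1}}(b_{1})+\Lambda_{\gamma_{2}}(b_{2})$. It suffices to prove $\Lambda\geq 0$, since both $b_{i}$ can be replaced by $-b_{i}$.

Let $e_{i}(\varepsilon)$ be given by Lemma \ref{variation} for $\gamma_{i}$ and $b_{i}$. By \eqref{var1} we can fix $\theta>0$ such that $|e_{i}(\theta r)|\leq r/C_{0}^{2}$ for $i=1,2$ and all small $r$. From now on $r=r_{k}$ with $k$ large, $e_{i}=e_{i}(\theta r)$ and $z=e_{1}e_{2}$. The terms of first order in $z$ cancel, so \eqref{product} and \eqref{var1} give:
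\begin{equation}\label{zsmall}
|z|\leq Cr^{2}.
\end{equation}

Let $F(h)=\varphi(hx)-\varphi(x)$ and $g_{i}=g_{x,y_{i}}$. Suppose $|h|\leq r/C_{0}^{2}$. Then $he_{1}$ and $hz$ belong to $U_{r}$ by \eqref{product}. Apply Lemma \ref{move} to $\gamma_{1}$ at the point $h$, and to $\gamma_{2}$ at the point $he_{1}$. Adding the two inequalities gives:
\begin{equation}\label{twomoves}
F(hz)-F(h)\leq \theta r\Lambda+g_{1}(he_{1})+g_{2}(hz)+o(r),
\end{equation}
uniformly in $h$.

Fix a smooth function $\chi\geq 0$ with integral one, supported in $U_{1/C_{0}^{2}}$, and let $\chi_{r}(h)=r^{-n}\chi(h/r)$. We integrate \eqref{twomoves} against $\chi_{r}$. Right translations preserve $\Ln$ and the gaps are nonnegative, so regularity of the two pairs implies:
\begin{equation}\label{gapterms}
\int \big(g_{1}(he_{1})+g_{2}(hz)\big)\chi_{r}(h)\dd h\leq C\big(\overline{g}_{r}(x,y_{1})+\overline{g}_{r}(x,y_{2})\big)=o(r).
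\end{equation}

\begin{claim}\label{leftside}
We have
\[\left|\int \big(F(hz)-F(h)\big)\chi_{r}(h)\dd h\right|\leq Cr^{1+1/s}.\]
\end{claim}

\begin{proof}
After a change of variables the integral becomes
\[\int_{U_{r}} F(h)\big(\chi_{r}(hz^{-1})-\chi_{r}(h)\big)\dd h.\]
Since $\varphi$ is Lipschitz near $x$, \eqref{Holder} gives $|F|\leq Cr^{1/s}$ on $U_{r}$. By \eqref{product} and \eqref{zsmall} we have $|hz^{-1}-h|\leq Cr^{2}$. The Euclidean gradient of $\chi_{r}$ is bounded by $Cr^{-n-1}$, so the difference in brackets is at most $Cr^{1-n}$. Since $\Ln(U_{r})=Cr^{n}$, the claim follows.
\end{proof}

Combining \eqref{twomoves}, \eqref{gapterms} and Claim \ref{leftside} yields $\theta r_{k}\Lambda\geq -o(r_{k})$. Hence $\Lambda\geq 0$, as required.
\end{proof}

\begin{corollary}\label{covector}
In the setting of Theorem \ref{linear}, both geodesics are normal, and:
\begin{enumerate}
\item if $p>1$ then $\gamma_{1}=\gamma_{2}$, so in particular $y_{1}=y_{2}$,
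\item if $p=1$ then, after parametrization by arclength, one of the geodesics is an initial segment of the other.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{linear}, the rule
\[W_{\gamma_{1}}(b_{1})+W_{\gamma_{2}}(b_{2})\mapsto \Lambda_{\gamma_{1}}(b_{1})+\Lambda_{\gamma_{2}}(b_{2})\]
defines a linear functional on a subspace of $\mathfrak{g}$. Extend it to $\lambda\in\mathfrak{g}^{*}$. For $i=1,2$ and every $b$ we then have
\[\int_{0}^{1}\langle \xi_{\lambda}(\gamma_{i}(t)),b(t)\rangle\dd t=\lambda(W_{\gamma_{i}}(b))=\Lambda_{\gamma_{i}}(b).\]
Let $a_{i}$ and $\ell_{i}$ be the control and length of $\gamma_{i}$. Since $b$ is arbitrary,
\begin{equation}\label{normaleq}
\xi_{\lambda}(\gamma_{i}(t))=\ell_{i}^{p-2}a_{i}(t) \qquad \mbox{for almost every }t,
\end{equation}
where the right side is read as $0$ if $\ell_{i}=0$.

Suppose $p>1$. Taking norms in \eqref{normaleq} and using continuity at $t=0$ gives $\ell_{1}^{p-1}=|\xi_{\lambda}(x)|=\ell_{2}^{p-1}$. If the common length $\ell$ is zero, both curves are constant, hence normal with covector $0$. Otherwise both are normal with covector $\ell^{2-p}\lambda$. They start from the same point, so they coincide.

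If $p=1$, then \eqref{normaleq} says that the two arclength parametrizations are normal with covector $\lambda$. Hence they agree on their common domain.
\end{proof}

\section{Regularity and optimal maps}\label{secmaps}

Corollary \ref{covector} is false without regularity, as one sees already on the real line.

\begin{example}
Let $\bbG=\bbR$, $p=1$ and $\varphi(x)=\psi(x)=|x|$. Then $(0,1)$ and $(0,-1)$ are contact pairs whose geodesics leave $0$ in opposite directions. For $|h|<1$ their gaps are $|h|-h$ and $|h|+h$, so neither pair is regular.
\end{example}

In this section we show that optimal plans ignore irregular pairs, and deduce Brenier's theorem. From now on $\mu=\rho_{0}\Ln$ and $\nu=\rho_{1}\Ln$ are compactly supported probability measures, and $\varphi,\psi,\Gamma$ are given by Theorem \ref{duality}. Constants may depend on all of these. The modulus of continuity in \eqref{H} is defined using Euclidean translations:
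\[\omega(r)=\max_{i=0,1}\ \sup_{|v|\leq r}\int |\rho_{i}(x+v)-\rho_{i}(x)|\dd x.\]

\subsection{Regular pairs}

We first check that $\omega$ also controls left translations.

\begin{lemma}\label{modulus}
If $|h|\leq r\leq 1$ then
\[\int|\rho_{i}(hx)-\rho_{i}(x)|\dd x\leq C\omega(r) \qquad\mbox{for } i=0,1.\]
\end{lemma}

\begin{proof}
Let $\rho$ be the Euclidean convolution of $\rho_{i}$ with a standard mollifier supported in $U_{r}$. Then $\|\rho-\rho_{i}\|_{L^{1}}\leq\omega(r)$. The gradient of the mollifier has integral zero, so also $\|D\rho\|_{L^{1}}\leq C\omega(r)/r$.

Let $Y$ be the right invariant vector field with $Y(0)=h$. Its flow is $x\mapsto (th)x$, which preserves $\Ln$, and $|Y|\leq C|h|$ on the support of $\rho$. Hence
\[\int|\rho(hx)-\rho(x)|\dd x\leq \|Y\rho\|_{L^{1}}\leq C\omega(r).\]
Left translation is an isometry of $L^{1}$, so the triangle inequality completes the proof.
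\end{proof}

\begin{proposition}\label{aeregular}
Let $p\geq 1$. Every optimal plan $\pi$ satisfies
\begin{equation}\label{meangap}
\int \overline{g}_{r}\dd\pi\leq Cr^{1/s}\omega(r) \qquad \mbox{for }0<r\leq 1.
\end{equation}
If \eqref{H} holds, then the sequence $r_{k}$ can be chosen so that every optimal plan is concentrated on the Borel set $R$ of regular pairs in $\Gamma$.
\end{proposition}

\begin{proof}
On $\Gamma$ we have $c(x,y)=\psi(y)-\varphi(x)$. For $h\in U_{r}$ and a function $u$, write
\[\Delta_{h}u(x)=u(hx)+u(h^{-1}x)-2u(x).\]
Since $\pi$ is concentrated on $\Gamma$ and has marginals $\mu$ and $\nu$,
\begin{equation}\label{identity}
\int \big(g_{x,y}(h)+g_{x,y}(h^{-1})\big)\dd\pi(x,y)=\int\rho_{0}\,\Delta_{h}\varphi\dd x-\int\rho_{1}\,\Delta_{h}\psi\dd y.
\end{equation}
Left invariance of $\Ln$ gives
\[\int\rho_{0}\,\Delta_{h}\varphi\dd x=-\int\big(\varphi(hx)-\varphi(x)\big)\big(\rho_{0}(hx)-\rho_{0}(x)\big)\dd x.\]
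The last integral involves only points for which $x$ and $hx$ both lie in the compact set $U_{1}\cdot\spt\mu\subset O$. There $|\varphi(hx)-\varphi(x)|\leq Cr^{1/s}$ by \eqref{Holder}. Hence, by Lemma \ref{modulus}, the integral has absolute value at most $Cr^{1/s}\omega(r)$. The term containing $\psi$ is estimated in the same way. Averaging \eqref{identity} over the symmetric set $U_{r}$ proves \eqref{meangap}.

If \eqref{H} holds, choose $r_{k}\to 0$ with $r_{k}\leq 1$ and $\omega(r_{k})\leq 2^{-k}r_{k}^{1-1/s}$. This choice does not depend on $\pi$. By \eqref{meangap},
\[\int\sum_{k}\frac{\overline{g}_{r_{k}}}{r_{k}}\dd\pi<\infty,\]
so $\pi$-almost every pair is regular. The set $R$ is Borel because each $\overline{g}_{r_{k}}$ is continuous on $\Gamma$.
\end{proof}

\subsection{Brenier's theorem}

The main result now follows by putting the two halves together.

\begin{theorem}\label{Brenier}
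Let $\bbG$ be a Carnot group of step $s$ and let $p>1$. Suppose $\mu=\rho_{0}\Ln$ and $\nu=\rho_{1}\Ln$ are compactly supported probability measures satisfying \eqref{H}. Then:
\begin{enumerate}
\item there is exactly one optimal plan for the cost $d^{p}$,
\item this plan is induced by a Borel map $T$, which is injective on a set of full $\mu$ measure,
\item for $\mu$-almost every $x$ there is exactly one geodesic from $x$ to $T(x)$, and it is normal.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $R$ be the set from Proposition \ref{aeregular}. By Corollary \ref{covector}(1), for each $x$ there is at most one $y$ with $(x,y)\in R$. Hence the Borel set $R$ is the graph of a Borel map $T$ defined on a Borel set $D$. Every optimal plan is concentrated on $R$, so $\mu(D)=1$ and every optimal plan equals $(\mathrm{id},T)_{\#}\mu$. Applying Corollary \ref{covector}(1) to the potentials $-\psi,-\varphi$ shows that $T$ is injective on $D$. Finally, (3) is the case $y_{1}=y_{2}=T(x)$ of the same corollary.
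\end{proof}

When $s=1$, condition \eqref{H} holds for all integrable densities. In higher step we have the following.

\begin{corollary}[Brenier's theorem]\label{BVgeneric}
In every Carnot group, the conclusions of Theorem \ref{Brenier} hold for all compactly supported probability densities $\rho_{0},\rho_{1}\in BV(\bbR^{n})$. They also hold for a dense $G_{\delta}$ set of pairs in $P\times P$, where $P\subset L^{1}$ is the set of probability densities vanishing outside a given Euclidean ball.
\end{corollary}

\begin{proof}
Densities of bounded variation satisfy $\omega(r)\leq Cr$, which implies \eqref{H}. For fixed $r$, the number $\omega(r)$ depends continuously on $(\rho_{0},\rho_{1})\in P\times P$. Hence the pairs satisfying $\omega(r)<r^{1-1/s}/j$ for some $r<1/j$ form an open set. The intersection of these sets over $j\in\bbN$ is the set where \eqref{H} holds. It contains all smooth pairs, so it is dense.
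\end{proof}

\section{Interpolation and the distance cost}\label{secinterp}

In this section $p\in\{1,2\}$, and the densities $\rho_{0},\rho_{1}$ belong to the Euclidean Sobolev space $W^{2,1}(\bbR^{n})$. Then \eqref{H} holds, and we fix the set $R$ from Proposition \ref{aeregular}.

By Corollary \ref{covector}, each $(x,y)\in R$ is joined by a unique geodesic $\gamma_{x,y}$. If $p=2$ we parametrize it on $[0,1]$ and set $\tau=1$ and $R_{\tau}=R$. If $p=1$ we parametrize it by arclength, and for $\tau>0$ we set
\[R_{\tau}=\{(x,y)\in R: d(x,y)\geq\tau\}.\]
In both cases the curves $\gamma_{x,y}$ are defined on $[0,\tau]$ for $(x,y)\in R_{\tau}$, and they stay in a fixed compact set. By uniqueness and the Arzel\`a--Ascoli theorem, the map $(x,y)\mapsto\gamma_{x,y}(t)$ is continuous on $R_{\tau}$ for each $t\in[0,\tau]$.

\subsection{Stability of geodesics}

The extra derivative improves the estimate for the mean gap.

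\begin{lemma}\label{quadratic}
Every optimal plan $\pi$ satisfies $\int\overline{g}_{r}\dd\pi\leq Cr^{2}$ for $0<r\leq 1$.
\end{lemma}

\begin{proof}
Let $h\in U_{r}$ and let $Y$ be as in the proof of Lemma \ref{modulus}. Taylor's formula along the flow of $Y$ gives
\[\|\Delta_{h}\rho_{i}\|_{L^{1}}\leq\|Y^{2}\rho_{i}\|_{L^{1}}\leq Cr^{2}\|\rho_{i}\|_{W^{2,1}}.\]
We have $\int\rho_{0}\,\Delta_{h}\varphi=\int\varphi\,\Delta_{h}\rho_{0}$, and $\varphi$ is bounded on $U_{1}\cdot\spt\mu$. The same holds for $\psi$ and $\rho_{1}$. Now average \eqref{identity} over $U_{r}$.
\end{proof}

Next we show that the gap compares the velocity of a geodesic with a single vector field, evaluated along parallel geodesics.

\begin{lemma}\label{field}
There is a Borel map $v\colon(0,\infty)\times\bbG\to V_{1}$ with the following property. If $(x,y)\in R_{\tau}$ and $\gamma=\gamma_{x,y}$ has control $a$, then for almost every $h\in U_{1}$:
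\[\frac{1}{2}\int_{0}^{\tau}|v(t,h\gamma(t))-a(t)|^{2}\dd t\leq g_{x,y}(h).\]
\end{lemma}

\begin{proof}
First suppose $p=2$. For $t>0$ and $z\in\bbG$ define
\[u(t,z)=\min\left\{\varphi(w)+\frac{d(w,z)^{2}}{2t}: w\in U_{1}\cdot\spt\mu\right\}.\]
This function is locally Lipschitz. Theorem \ref{Pansu} gives a Borel null set outside which $u$ is Pansu differentiable on $\bbR\times\bbG$. Let $v$ be the horizontal gradient of $u$ in the variable $z$ outside this set, and let $v=0$ on it.

The triangle inequality for $d$, together with $(A+B)^{2}/(t+\delta)\leq A^{2}/t+B^{2}/\delta$, shows that
\[u(t+\delta,z\exp(\delta X))\leq u(t,z)+\delta|X|^{2}/2 \qquad\mbox{for }X\in V_{1},\ \delta>0.\]
Taking $X=v(t,z)$ and letting $\delta\to 0$, we obtain $\partial_{t}u+|v|^{2}/2\leq 0$ outside the null set.

For each $t$ the map $h\mapsto h\gamma(t)$ preserves $\Ln$. By Fubini's theorem, for almost every $h$ the point $(t,h\gamma(t))$ avoids the null set for almost every $t$. Fix such an $h\in U_{1}$. The $V_{1}$ component of $h\gamma$ has derivative $a$, so for almost every $t$:
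\[\frac{|a|^{2}}{2}-\frac{\mathrm{d}}{\mathrm{d}t}u(t,h\gamma(t))=\frac{|a|^{2}}{2}-\partial_{t}u-\langle v,a\rangle\geq\frac{|v-a|^{2}}{2}.\]
Integrate from $\delta$ to $1$. By \eqref{admissible} we have $u(1,hy)\geq\psi(hy)$. Taking $w=hx$ in the definition of $u$ gives $u(\delta,h\gamma(\delta))\leq\varphi(hx)+\delta c(x,y)$. Since $|a|^{2}/2=c(x,y)$, the integral of the left side is at most $g_{x,y}(h)$. Letting $\delta\to 0$ finishes this case.

If $p=1$, let $v(t,z)=\nabla_{H}f(z)$ outside a Borel null set, and $v=0$ on that set. Then $|v|\leq 1=|a|$. Arguing as above, for almost every $h$:
\[g_{x,y}(h)=\int_{0}^{d(x,y)}\big(1-\langle v,a\rangle\big)\dd t\geq\frac{1}{2}\int_{0}^{\tau}|v-a|^{2}\dd t. \qedhere\]
\end{proof}

The two lemmas prevent the geodesics from focusing onto a null set.

\begin{proposition}\label{ac}
Let $\pi$ be an optimal plan, $t\in[0,\tau]$, and let $N\subset\bbG$ be a Borel set with $\Ln(N)=0$. Then
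\[\pi\big(\{(x,y)\in R_{\tau}:\gamma_{x,y}(t)\in N\}\big)=0.\]
\end{proposition}

\begin{proof}
By inner regularity we may assume $N$ is compact. Fix $J\in\bbN$ and $r>0$ with $C_{0}2^{J}r\leq 1$. The constants below depend on neither $J$ nor $r$. Let $s_{j}=2^{j}r$ and define
\[S(x,y)=\sum_{j=1}^{J}s_{j}^{-2}\,\overline{g}_{C_{0}s_{j}}(x,y).\]
Lemma \ref{quadratic} gives $\int S\dd\pi\leq CJ$.

\begin{claim}\label{crossing}
There is $\kappa>0$ such that the following holds. Suppose $(x,y),(x',y')\in R_{\tau}$, and let $\gamma=\gamma_{x,y}$, $\sigma=\gamma_{x',y'}$ and $k=\sigma\gamma^{-1}$. If $|k(t)|\leq r$ and $|k(0)|\geq 2^{J}r$, then
\[S(x,y)+S(x',y')\geq 2\kappa J^{2}.\]
\end{claim}

\begin{proof}
For $0\leq j\leq J$, let $t_{j}$ be the last time in $[0,t]$ at which $|k|=s_{j}$. The intervals $I_{j}=[t_{j},t_{j-1}]$, $1\leq j\leq J$, have disjoint interiors, and $|k|\leq s_{j}$ on $I_{j}$. By \eqref{quotient},
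\begin{equation}\label{cross1}
\frac{s_{j}}{2}\leq C\int_{I_{j}}|a_{\sigma}-a_{\gamma}|\leq C|I_{j}|^{1/2}\Big(\int_{I_{j}}|a_{\sigma}-a_{\gamma}|^{2}\Big)^{1/2}.
\end{equation}
At any time in $I_{j}$, and for any $h\in U_{s_{j}}$, we have $h\sigma=(hk)\gamma$ and $hk\in U_{C_{0}s_{j}}$. Suppressing the time variable,
\[|a_{\sigma}-a_{\gamma}|^{2}\leq 2|v(h\sigma)-a_{\sigma}|^{2}+2|v(hk\gamma)-a_{\gamma}|^{2}.\]
Average over $h\in U_{s_{j}}$, and use right invariance of $\Ln$ in the second term. This gives
\[|a_{\sigma}-a_{\gamma}|^{2}\leq 2C_{0}^{n}\avg_{h\in U_{C_{0}s_{j}}}\Big(|v(h\sigma)-a_{\sigma}|^{2}+|v(h\gamma)-a_{\gamma}|^{2}\Big).\]
Integrating over $I_{j}$ and applying Lemma \ref{field}, we obtain:
\begin{equation}\label{cross2}
\int_{I_{j}}|a_{\sigma}-a_{\gamma}|^{2}\leq C\big(\overline{g}_{C_{0}s_{j}}(x,y)+\overline{g}_{C_{0}s_{j}}(x',y')\big).
\end{equation}
Substitute \eqref{cross2} into \eqref{cross1}, divide by $s_{j}$ and sum over $j$. Since $\sum_{j}|I_{j}|\leq\tau$, the Cauchy--Schwarz inequality yields
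\[J\leq C\tau^{1/2}\big(S(x,y)+S(x',y')\big)^{1/2}. \qedhere\]
\end{proof}

Let $E=\{(x,y)\in R_{\tau}:S(x,y)<\kappa J^{2}\}$. By Markov's inequality, $\pi(R_{\tau}\setminus E)\leq C/J$.

Take a grid of Euclidean cubes of side $r/C_{1}$, and let $M_{r}$ be the number of cubes meeting $N$. We choose the constant $C_{1}$ so that any two points $z,z'$ in one of these cubes satisfy $|z'z^{-1}|\leq r$. Since $N$ is compact and null, $M_{r}r^{n}\to 0$ as $r\to 0$.

Consider the pairs in $E$ whose geodesics lie in a given one of these cubes at time $t$. If $(x,y)$ is one such pair, then Claim \ref{crossing} shows that the first points of all the others lie in $U_{2^{J}r}\cdot x$. Hence the first points of all pairs in $E$ with $\gamma_{x,y}(t)\in N$ lie in a compact set $A_{r}$ satisfying
\[\Ln(A_{r})\leq C2^{Jn}M_{r}r^{n}.\]
The measure in the statement is therefore at most $C/J+\mu(A_{r})$. Since $\mu$ is absolutely continuous, $\mu(A_{r})\to 0$ as $r\to 0$ with $J$ fixed. Letting $J\to\infty$ completes the proof.
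\end{proof}

\subsection{Absolute continuity and Monge's problem}

For $p=2$, Proposition \ref{ac} can be restated as follows.

\begin{theorem}\label{interpolation}
Let $\mu$ and $\nu$ be probability measures on a Carnot group with compactly supported densities in $W^{2,1}(\bbR^{n})$. Let $T$ be the optimal map for the cost $d^{2}$, and let $T_{t}(x)=\gamma_{x,T(x)}(t)$. Then $(T_{t})_{\#}\mu$ is absolutely continuous for every $t\in[0,1]$.
\end{theorem}

For $p=1$, optimal plans need not be unique, because mass can be rearranged along a geodesic. We select one by a second minimization.

\begin{theorem}\label{distancecost}
Let $\mu$ and $\nu$ be probability measures on a Carnot group with compactly supported densities in $W^{2,1}(\bbR^{n})$. Among the optimal plans for the cost $d$, exactly one minimizes $\int d^{2}\dd\pi$, and it is induced by a map.
\end{theorem}

\begin{proof}
The set of optimal plans is convex and weakly compact, so a minimizer $\pi$ exists. It suffices to show that every minimizer is induced by a map. Uniqueness then follows by averaging two minimizers.

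The plan $\pi$ is optimal for the lower semicontinuous cost which equals $d^{2}$ on $\Gamma$ and $+\infty$ elsewhere. An optimal plan of finite cost is concentrated on a cyclically monotone Borel set \cite[Theorem 6.1.4]{AGS}. Hence there is a Borel set $\Sigma\subset R$ with $\pi(\Sigma)=1$ such that
\begin{equation}\label{monotone}
d(x,y)^{2}+d(x',w)^{2}\leq d(x,w)^{2}+d(x',y)^{2}
\end{equation}
whenever $(x,y),(x',w)\in\Sigma$ and $(x,w),(x',y)\in\Gamma$.

Let $\Sigma_{x}=\{y:(x,y)\in\Sigma\}$, and let $\pi_{x}$ be the disintegration of $\pi$ with respect to $\mu$. On $\Sigma_{x}$ we have $f(y)=f(x)+d(x,y)$, so Corollary \ref{covector}(2) shows that $f$ is injective there. Suppose $\pi$ is not induced by a map. Then there are rationals $q<q'$ and a Borel set $B$ with $\mu(B)>0$ such that, for every $x\in B$, the measure $\pi_{x}$ gives positive mass to both
\[\Sigma_{x}\cap\{f<q\} \qquad\mbox{and}\qquad \Sigma_{x}\cap\{f>q'\}.\]
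In particular $f<q$ on $B$. Choose a compact set
\[\Sigma'\subset\{(x,y)\in\Sigma: x\in B,\ f(y)>q'\}\]
with $\pi(\Sigma')>0$. Then $\Sigma'\subset R_{\tau}$ for $\tau=q'-q$.

For $0<t\leq\tau$, the set $\{\gamma_{x,y}(t):(x,y)\in\Sigma'\}$ is compact, and it has positive Lebesgue measure by Proposition \ref{ac}. Uncountably many such sets cannot be pairwise disjoint. Hence there are $0<t'<t\leq\tau$ and $(x,y),(x',y')\in\Sigma'$ such that
\[z:=\gamma_{x,y}(t)=\gamma_{x',y'}(t').\]

Since $f$ is $1$-Lipschitz and $z$ lies on a geodesic from $x$ to $y$, both $(x,z)$ and $(z,y)$ are contact pairs, and $g_{x,y}=g_{x,z}+g_{z,y}$. Gaps are nonnegative, so $(x,z)$ is regular. Likewise $(x',z)$ is regular. Apply Corollary \ref{covector}(2) to the potential $-f$ and the two reversed geodesics starting from $z$. It shows that $x'=\gamma_{x,y}(t-t')$. Thus $(x,x')$ and $(x',y)$ are contact pairs, and $f(x')>f(x)$.

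Since $x'\in B$, there is $w\in\Sigma_{x'}$ with $f(w)<q<f(y)$. We have
\[f(w)-f(x)=d(x,x')+d(x',w)\geq d(x,w),\]
so $(x,w)$ is also a contact pair. Therefore \eqref{monotone} applies, and each distance in it is a difference of values of $f$. Its left side minus its right side equals
\[2\big(f(x')-f(x)\big)\big(f(y)-f(w)\big)>0.\]
This contradiction shows that $\pi$ is induced by a map.
\end{proof}

\end{document}
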